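# The complexity of computing the Ehrhart quasi-polynomial of a rational simplex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the coefficient of $n^{d-k}$ in the Ehrhart quasi-polynomial of a $d$-dimensional rational simplex with $b$-bit data in time $d^{k+O(1)}b^{k-1+\varepsilon}$ for fixed $k\ge2$, and in time $(db)^{O(k)}$ when $k$ varies. In earlier algorithms the exponent of $b$ is of order $k\log k$. The algorithm rests on a signed decomposition of a $k$-dimensional cone of index $D$ into $O((\log D)^{k-1})$ cones of bounded index, and we prove that this bound is optimal. We also show that the problem is W[1]-hard. Lowering the exponent $k-1$, even for counting integer points in a $k$-dimensional simplex, would improve exponentially on exhaustive search for CNF formulas of polynomial size.

## 1. Introduction and main results

Let
$$\Delta=\{x\in\mathbb R^d:\ \langle a_i,x\rangle\ge\beta_i,\ i=0,\dots,d\},\qquad a_i\in\mathbb Z^d,\ \beta_i\in\mathbb Z,$$
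be a $d$-dimensional simplex. By Ehrhart's theorem,
$$|n\Delta\cap\mathbb Z^d|=\sum_{i=0}^d e_i(\Delta;n)\,n^i\qquad\text{for } n\in\mathbb N,$$
where $e_i(\Delta;n)$ has period $t$ in $n$ whenever $t\Delta$ has integer vertices. We ask how fast $e_{d-k}(\Delta;n)$ can be computed. Time is measured in bit operations, and $b$ bounds the bit length of $n$, of the $\beta_i$ and of the coordinates of the $a_i$.

Barvinok proved that integer points can be counted in polynomial time for fixed $d$ [Ba94], and that $e_{d-k}(\Delta;n)$ can be computed in polynomial time for fixed $k$ [Ba06]. Baldoni, Berline, De Loera, Köppe and Vergne [B+12] reduced the second problem to $O(d^{k+1})$ cones of dimension at most $k$ and obtained closed formulas, also with weights; see also [BV07].

These algorithms use the recursion of [Ba94]. On a $k$-dimensional cone of index $D$ it has branching $k$ and depth about $k\log\log D$, which leads to the running time $d^{k+O(1)}b^{O(k\log k)}$. For counting, the exponent is sometimes quoted as $O(d)$, but the recursion yields $O(d\log d)$, and this is the best known bound according to [D+26]. The recent alternative [XZ26] has an unspecified exponent depending on $d$.

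Our main result is the following. Throughout, $c$ denotes a sufficiently large absolute constant.

**(1.1) Theorem.**

1. *For fixed $k\ge2$ and $\varepsilon>0$, the number $e_{d-k}(\Delta;n)$ can be computed in time $O(d^{k+c}\,b^{k-1+\varepsilon})$.*
2. *If $k$ is a part of the input, it can be computed in time $k^{O(k)}(db)^{k+c}$, and hence in time $(db)^{O(k)}$.*

In particular, for fixed $d\ge2$ the integer points of $\Delta$ can be counted in time $O(b^{d-1+\varepsilon})$. We prove Theorem 1.1 in Section 6. The remaining results show in what sense it is optimal.

### (1.2) Short rational functions

Let $C\subset\mathbb R^k$ be the closed cone spanned by $k$ linearly independent integer vectors. The absolute value of their determinant is the *index* of $C$. The algorithms above produce identities
$$\sum_{m\in C\cap\mathbb Z^k}\mathbf x^m=\sum_{j=1}^s\pm\frac{\mathbf x^{m_j}}{(1-\mathbf x^{u_{j1}})\cdots(1-\mathbf x^{u_{jk}})},\qquad m_j\in\mathbb Z^k,\ u_{ji}\in\mathbb Z^k\setminus\{0\}.\tag{1.2.1}$$
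Let $s_k(D)$ be the least number of terms that suffices for all cones of index at most $D$.

**(1.3) Theorem.** *For $k\ge2$ there is $c_k>0$ such that for all $D\ge2$*
$$c_k(\log_2D)^{k-1}\le s_k(D)\le k^{O(k)}(\log_2D)^{k-1}.$$
*For fixed $k$, the worst-case number of unimodular cones in a signed decomposition, modulo cones of smaller dimension, is also of order $(\log D)^{k-1}$.*

Theorem 1.3 is unconditional. It is proved in Section 4. For arbitrary algorithms we obtain lower bounds by reductions, proved in Section 8.

**(1.4) Theorem.**

1. *Deciding whether a graph with $N$ vertices has a clique of size $k-1$ reduces in time $f(k)N^{O(1)}$, with $f$ computable, to computing $e_0(\Delta;1)$ for simplices $\Delta\subset\mathbb R^k$ with $b\le f(k)N^3$.*
2. *Fix $d\ge k\ge2$ and $\alpha>1$. If $e_{d-k}(\Delta;1)$ can be computed in time $O(b^\alpha)$, then satisfiability of CNF formulas with $N$ variables and $N^{O(1)}$ clauses of any width can be decided in time $2^{\alpha N/(k-1)+o(N)}$.*
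3. *Fix $k\ge2$ and $\alpha\ge c$. If $e_{d-k}(\Delta;1)$ can be computed for all $d$ in time $d^\alpha b^{O(1)}$, then satisfiability of CNF formulas with $N$ variables and $m$ clauses can be decided in time $2^{\alpha N/k}(Nm)^{O(1)}$.*

*In Part 1, and in Part 2 with $d=k$, one may replace $e_0(\Delta;1)$ by $|\Delta\cap\mathbb Z^k|$.*

By Part 1, there is no algorithm with running time $f(k)(db)^{O(1)}$ unless $\mathrm{FPT}=\mathrm W[1]$. Likewise, the exponent $O(k)$ in Theorem 1.1 cannot be replaced by $o(k)$ unless $k$-cliques can be found in time $f(k)N^{o(k)}$. Suppose further that for no $\delta>0$ CNF formulas of polynomial size can be decided in time $O((2-\delta)^N)$. Then the best exponent of $b$ is **exactly $k-1$**, and the best exponent of $d$ is $k+O(1)$.

We do not use the Exponential Time Hypothesis or its strong form. Both concern clauses of bounded width and were reported to be false in October 2026. See [Mo26] for the status of the assumptions on cliques, and [K+26] for clauses of unbounded width. Our assumption on formulas of polynomial size is stronger than the one considered in [K+26], but we know of no algorithm that violates it.

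### (1.5) The main ingredients

As in [AR79] and [Ba94], new generators come from Minkowski's theorem. Instead of inserting them one at a time, we take a shortest vector for each norm in a $(k-1)$-dimensional grid of norms. These vectors label the grid as in Sperner's lemma, and a degree argument gives the whole decomposition at once. Half-open cones are used as in [KV08]. With a coarse grid the construction becomes a divide-and-conquer algorithm, in the spirit of the fast Euclidean algorithm [Sc71].

The lower bounds come from totally real number fields, which were used in [BHL92] to construct integer hulls with many vertices. For Theorem 1.4 we use Shintani's cones [Sh76] and their cocycle property, cf. [CDG15]. They turn a few large cones into a sum over a $(k-1)$-dimensional box of units. Assignments are encoded by Chinese remaindering, as in [SM73].

## 2. Cones and their generating functions

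### (2.1) Generating functions

Let $\Lambda\subset\mathbb R^k$ be a lattice and let $v_1,\dots,v_k\in\Lambda$ be linearly independent. From now on, a *cone* with these generators is the set $C$ of all $\sum t_iv_i$, where for each $i$ one of the conditions $t_i\ge0$ or $t_i>0$ is imposed. Its index $D$ is the index of $\sum\mathbb Zv_i$ in $\Lambda$.

For $y\in\mathbb Q\Lambda$ and $z_i=\langle\xi,v_i\rangle$, let
$$F(y,C;\xi)=\sum_{x\in(y+C)\cap\Lambda}e^{\langle\xi,x-y\rangle}=\sum_\eta\prod_{i=1}^k\frac{e^{\eta_iz_i}}{1-e^{z_i}}.\tag{2.1.1}$$
Here $\eta$ runs over the $D$ vectors with $y+\sum\eta_iv_i\in\Lambda$ and with $\eta_i\in[0,1)$ or $\eta_i\in(0,1]$, according to the condition on $t_i$. The function $F$ is meromorphic in $\xi$ and depends on $y$ only modulo $\Lambda$. In terms of the Bernoulli polynomials $B_m$, we have $F(y,C;\tau\xi)=\sum_{r\ge-k}F_r(y,C;\xi)\tau^r$ with
$$F_r(y,C;\xi)=(-1)^k\sum_\eta\ \sum_{\substack{m_1+\dots+m_k=k+r\\ m_i\ge0}}\ \prod_{i=1}^k\frac{B_{m_i}(\eta_i)}{m_i!}\,z_i^{m_i-1}.\tag{2.1.2}$$

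We use two standard facts, see [BP99]. First, a linear relation among the indicators of rational polyhedra, possibly half-open, implies the same relation among the meromorphic functions $\sum e^{\langle\xi,x\rangle}$ summed over their lattice points. Second, by Brion's theorem, this function for a polytope is the sum of the functions for its tangent cones at the vertices.

### (2.2) Oriented cones

Let $k\ge2$ and let $W$ be a finite set of vectors in an open half-space $\{\ell>0\}$. Let $\omega$ be *generic*, that is, outside every proper subspace spanned by vectors of $W$. For a basis $w=(w_1,\dots,w_k)$ taken from $W$, let $C(w)$ be the set of $x$ such that $x+\epsilon\omega\in\sum\mathbb R_+w_i$ for all small $\epsilon>0$. This is a cone in the above sense: $t_i=0$ is allowed exactly when the $i$-th coordinate of $\omega$ in the basis $w$ is positive.

Writing $[\,\cdot\,]$ for the indicator, we let
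$$\chi(w)=\operatorname{sgn}\det(w)\,[C(w)],$$
and $\chi(w)=0$ if $w$ is linearly dependent.

**(2.3) Lemma.**

1. *For $w_0,\dots,w_k\in W$ we have $\sum_i(-1)^i\chi(w_0,\dots,\widehat{w_i},\dots,w_k)=0$.*
2. *Let $v_1,\dots,v_k\in W$ be a basis and let $T$ be a triangulated simplex with corners $1,\dots,k$. Suppose that each vertex $t$ of the triangulation has a label $w(t)\in W$, and that $w(t)\in\operatorname{span}(v_j:j\ne i)$ whenever $t$ lies in the facet opposite to the corner $i$. Then*
$$\chi(v_1,\dots,v_k)=\sum_\sigma\chi(w(\sigma)),$$
*where $\sigma$ runs over the maximal simplices, oriented as $T$.*

*Proof.* We rescale the vectors so that $W$ lies in the hyperplane $H=\{\ell=1\}$. Fix $x$ and let $x'=x+\epsilon\omega$ with $\epsilon>0$ small. Then $x'$ is generic. If $\ell(x')\le0$, all terms vanish at $x$. Otherwise $\chi(w)(x)$ is the degree, at the point $p=x'/\ell(x')$, of the affine simplex in $H$ with vertices $w$. Part 1 says that a boundary has degree $0$.

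For Part 2, compare the piecewise linear map $T\to H$ given by the labels with the affine map sending the corner $i$ to $v_i$. Both send the facet opposite to $i$ into $\operatorname{span}(v_j:j\ne i)$, and so does the linear homotopy between them. Hence the homotopy keeps $\partial T$ away from $p$, and the two degrees at $p$ agree. ∎

## 3. Decomposing a cone

**(3.1) Proposition.** *Let $C\subset\mathbb R^k$, $k\ge2$, be a closed cone of index $D$. Let $h$ and $q$ be positive integers with*
$$2^{hq}>k^{k/2}D^{k-1}.$$
*Then $[C]$ is a signed sum of the indicators of at most $q^{k-1}$ cones, each of index at most $(2^h\sqrt k)^k$.*

*Proof.* We use the generators of $C$ as the basis. Then $C=\mathbb R^k_+$, $\mathbb Z^k\subset\Lambda\subset D^{-1}\mathbb Z^k$ and $\det\Lambda=1/D$. Let
$$T=\{t\in\mathbb R^k_+:\ t_1+\dots+t_k=q\}.$$
In the coordinates $s_i=t_1+\dots+t_i$ it is the simplex $0\le s_1\le\dots\le s_{k-1}\le q$. The standard triangulation of the unit cubes by coordinate orderings cuts $T$ into $q^{k-1}$ simplices with integer vertices. Two vertices $t,t'$ of the same simplex satisfy $|t_i-t'_i|\le1$ for all $i$.

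For a vertex $t$, let $w(t)$ be a shortest non-zero vector of $\Lambda$ in the norm
$$\|x\|_t^2=\sum_i4^{-ht_i}x_i^2.$$
Define $\rho$ by $\rho^k2^{hq}=1/D$. The box $|x_i|\le2^{ht_i}\rho$ has volume $2^k\det\Lambda$. Minkowski's theorem and the hypothesis therefore give
$$\|w(t)\|_t\le\sqrt k\,\rho<1/D.$$
If $t_i=0$, the $i$-th coordinate of $w(t)$ is less than $1/D$ in absolute value, so it is $0$. This is the boundary condition of Lemma 2.3.

All coordinates of the labels lie in $D^{-1}\mathbb Z$ and are at most $2^{hq}$ in absolute value. Let $\omega=(1,X,\dots,X^{k-1})$ with $X=2+k!\,(2^{hq}D)^k$. By Cauchy's bound on the roots of a polynomial, $\omega$ is generic for the labels and the basis vectors, and $\langle\omega,w(t)\rangle\ne0$. We choose the signs of the labels so that $\langle\omega,w(t)\rangle>0$. Since $\omega$ is interior to $C$, Lemma 2.3 gives $[C]=\sum_\sigma\chi(w(\sigma))$.

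Finally, let $t$ be a vertex of $\sigma$. Every label of $\sigma$ has $\|\cdot\|_t$-norm at most $2^h\sqrt k\rho$. By Hadamard's inequality, the index of $C(w(\sigma))$ is
$$D\,|\det w(\sigma)|\le D\,2^{hq}\,(2^h\sqrt k\rho)^k=(2^h\sqrt k)^k.\qquad∎$$

## 4. Proof of Theorem 1.3

### (4.1) The upper bound

We apply Proposition 3.1 with $h=1$ and $q=O(k\log k+k\log D)$. By (2.1.1), each cone contributes at most $(2\sqrt k)^k$ terms to (1.2.1), which gives the bound. Cones of bounded index fall into finitely many $GL_k(\mathbb Z)$-classes, and each has a unimodular triangulation. This gives the upper bound for unimodular cones.

### (4.2) The lower bound

Constants in this subsection depend on $k$ only. Let $\Lambda\subset\mathbb R^k$ be the ring of integers of a totally real field of degree $k$, embedded by its $k$ real places, and identified with $\mathbb Z^k$ by a choice of basis. Then $|u_1\cdots u_k|\ge1$ for every non-zero $u\in\Lambda$.

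For large $Q$, choose $v_i\in\Lambda$ within bounded distance of $Q$ times the $i$-th coordinate vector. The cone spanned by the $v_i$ has index $D\asymp Q^k$. In (1.2.1) we substitute $\mathbf x^m=e^{\tau\langle\xi,m\rangle}$ and compare the coefficients of $\tau^{-k}$:
$$\frac D{\prod_i\langle\xi,v_i\rangle}=\sum_{j=1}^s\frac{\pm1}{\prod_i\langle\xi,u_{ji}\rangle}.\tag{4.2.1}$$
A signed decomposition into $s$ unimodular cones gives an identity of the same form, since cones of smaller dimension have poles of smaller order. So it suffices to deduce from (4.2.1) that $s\gg(\log Q)^{k-1}$.

Let $H=\{t\in\mathbb R^k:\sum t_i=0\}$, and for $t\in H$ let $|x|_t^2=\sum e^{2t_i}x_i^2$. For a non-zero $u\in\Lambda$, let $t^u\in H$ have coordinates $\frac1k\ln|u_1\cdots u_k|-\ln|u_i|$. Then
$$|u|_t\ge\exp\max_i(t_i-t^u_i)\ge1.\tag{4.2.2}$$
Let $\Omega=\{t\in H:|t_i|\le\frac12\ln Q\text{ for all }i\}$. For $t\in\Omega$ we have $|v_i|_t=O(Qe^{t_i})$, and hence $\prod_i|v_i|_t=O(D)$.

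Fix $t\in\Omega$, let $g$ be a standard Gaussian vector, and put $\xi_i=e^{t_i}g_i$. We raise the absolute value of (4.2.1) to the power $\gamma=1/(2k)$ and take expectations. Since $|\langle\xi,v_i\rangle|\le|g|\,|v_i|_t$, the left side is bounded below by a positive constant.

On the right side we use subadditivity of $x\mapsto x^\gamma$. The variable $\langle\xi,u\rangle$ is Gaussian with variance $|u|_t^2$, so Hölder's inequality and (4.2.2) give
$$\mathbf E\prod_i|\langle\xi,u_{ji}\rangle|^{-\gamma}\le\prod_i\bigl(\mathbf E|\langle\xi,u_{ji}\rangle|^{-1/2}\bigr)^{1/k}\ll\prod_i|u_{ji}|_t^{-\gamma}\le|u_{j1}|_t^{-\gamma}.$$
Thus $1\ll\sum_j|u_{j1}|_t^{-\gamma}$ for every $t\in\Omega$. Integrating and using (4.2.2) again, we get
$$(\log Q)^{k-1}\ll\operatorname{vol}\Omega\ll s\int_He^{-\gamma\max_it_i}\,dt.$$
The integral is finite and depends on $k$ only. ∎

## 5. Computing the Laurent expansion

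We use the following algorithms.

- Arithmetic operations and greatest common divisors take quasi-linear time [Sc71].
- The Hermite normal form of a $d\times d$ or smaller integer matrix with $b$-bit entries can be found in time $d^{O(1)}b^{1+o(1)}$ [HM91].
- A shortest vector of a $k$-dimensional lattice with a $b$-bit basis can be found in time $b^{1+o(1)}$ for fixed $k$ [ER01], and in time $k^{O(k)}b^{O(1)}$ in general [Ka87].

Long sums of fractions are added along a balanced binary tree, in time quasi-linear in their total size.

**(5.1) Proposition.** *Let $C\subset\mathbb R^j$, $j\le k$, be a cone. Suppose that its generators, a basis of $\Lambda$ and $y$ are given by $b$-bit rationals. Then the polynomials $z_1\cdots z_j\,F_r(y,C;\xi)$, $-j\le r\le k$, can be computed*

1. *in time $O(b^{k-1+\varepsilon})$, for fixed $k\ge2$ and $\varepsilon>0$;*
2. *in time $k^{O(k)}b^{k+O(1)}$, if $k$ is a part of the input.*

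*Proof.* For $j=1$ we pass to the primitive generator and use (2.1.2). Let $j\ge2$.

We first *normalize* the problem. In the basis of the generators, $\Lambda$ has a Hermite basis with entries in $D^{-1}\mathbb Z\cap[0,1]$. Let $y'$ be the coordinatewise smallest point of $D^{-1}\mathbb Z^j$ in $y+C$. Then
$$F(y,C;\xi)=e^{\langle\xi,y'-y\rangle}F(y',\mathbb R^j_+;\xi),$$
and on the right side $y'$ may be reduced modulo $\mathbb Z^j$ inside $F$. For fixed $k$ this takes quasi-linear time. The normalized input has $O(1+\log D)$ bits, and by (2.1.2) so does its output.

*Part 1.* Let $\mathcal T(\lambda)$ be the time needed for normalized problems with $\log_2D\le\lambda$. Fix an integer $q>2j^2$, and apply Proposition 3.1 with the least admissible $h$. The resulting cones have indices $D'$ with
$$\log_2D'\le j^2\lambda/q+O_j(1)\le2j^2\lambda/q$$
as soon as $\lambda$ exceeds a constant. Below that constant we use (2.1.2).

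The decomposition requires a bounded number of shortest vector computations on $O(\lambda)$-bit data. We normalize the at most $q^{j-1}$ new problems and solve them recursively. The answers are rational functions of bounded degree with $O(\lambda)$-bit coefficients, so combining them takes a bounded number of arithmetic operations. Therefore
$$\mathcal T(\lambda)\le q^{j-1}\,\mathcal T(2j^2\lambda/q)+\lambda^{1+o(1)}.$$
It follows that $\mathcal T(\lambda)=O(\lambda^\alpha)$ with
$$\alpha=(j-1)\frac{\log q}{\log(q/2j^2)}>1.$$
For large $q$ we have $\alpha<j-1+\varepsilon$.

*Part 2.* We apply Proposition 3.1 once, with $h=1$ and $q\le k^{O(1)}b$. This gives at most $k^{O(k)}b^{k-1}$ cones of index at most $(2\sqrt k)^k$. For each of them we list the vectors $\eta$ and evaluate (2.1.2) at the points of the grid $Y\omega+\{0,\dots,2k\}^j$. Here $\omega$ is the vector from Section 3 and $Y=3k^22^qD$, so no denominator vanishes. We add the values and recover the required polynomials, of degree at most $2k$, by interpolation. ∎

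## 6. Computing $e_{d-k}(\Delta;n)$

We prove Theorem 1.1. The reduction to small cones is a variant of the one in [B+12].

Let $\sum_{i=0}^d\mu_ia_i=0$ with positive integers $\mu_i$, and let $\xi=\sum_ii\mu_ia_i$. Let $p$ be the vertex opposite to the facet $i_0$. The map $x\mapsto(\langle a_i,x\rangle)_{i\ne i_0}$ takes $\mathbb Z^d$ to a sublattice $\Lambda\subset\mathbb Z^d$ of some index $\delta$. It takes the tangent cone of $n\Delta$ at $np$ to $n\beta+\mathbb R^d_+$, where $\beta=(\beta_i)_{i\ne i_0}$. In these coordinates $\xi$ becomes the vector $\zeta$ with $\zeta_i=(i-i_0)\mu_i\ne0$.

Let $G_p(\tau)=F(n\beta,\mathbb R^d_+;\tau\zeta)$, which is periodic in $n$. By Brion's theorem, $|n\Delta\cap\mathbb Z^d|$ is the constant term of $\sum_pe^{\tau n\langle\xi,p\rangle}G_p(\tau)$. Hence
$$e_{d-k}(\Delta;n)=\sum_p\frac{\langle\xi,p\rangle^{d-k}}{(d-k)!}\,[\tau^{k-d}]\,G_p(\tau).\tag{6.1}$$

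Let $\psi$ run over the characters of $\mathbb Z^d/\Lambda$, and let $\psi_i$ be the value of $\psi$ on the $i$-th coordinate vector. Then
$$\delta\,G_p(\tau)=\sum_\psi\psi(n\beta)\prod_i\frac1{1-\psi_ie^{\tau\zeta_i}}.\tag{6.2}$$
The term of $\psi$ has a pole of order $d-|\operatorname{supp}\psi|$, where $\operatorname{supp}\psi=\{i:\psi_i\ne1\}$.

For a set $I$ of coordinates, let $\Lambda_I\subset\mathbb Z^I$ be the projection of $\Lambda$ and let $\delta_I$ be its index. Let $G_I(\tau)=F(n\beta_I,\mathbb R^I_+;\tau\zeta_I)$, formed with the lattice $\Lambda_I$, with $G_\emptyset=1$. The characters supported in $I$ are exactly those of $\mathbb Z^I/\Lambda_I$. So their part of (6.2) equals $\delta_IG_I(\tau)\prod_{i\notin I}(1-e^{\tau\zeta_i})^{-1}$.

Define integers $\lambda_k,\dots,\lambda_0$ by the triangular system
$$\sum_{i=j}^k\binom{d-j}{i-j}\lambda_i=1,\qquad j=0,\dots,k.$$
With weights $\lambda_{|I|}$, every character with support of size at most $k$ is counted exactly once. Therefore
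$$\delta\,G_p(\tau)=\sum_{|I|\le k}\lambda_{|I|}\,\delta_I\,G_I(\tau)\prod_{i\notin I}\frac1{1-e^{\tau\zeta_i}}+O(\tau^{k-d+1}).\tag{6.3}$$

For (6.1) we need only the first $k+1$ terms of each Laurent series in (6.3). The index $\delta_I$ divides a non-zero minor of order $|I|$ of the matrix of the $a_i$. Hence a Hermite basis of $\Lambda_I$ has entries of $O(k(b+\log k))$ bits. We take $\delta_I$ times the coordinate vectors as generators and expand $G_I$ by Proposition 5.1.

There are $O(d^{k+1})$ pairs $(p,I)$. Apart from Proposition 5.1, each requires $k^{O(k)}d^{O(1)}$ operations on numbers of $d^{O(1)}b$ bits. Both parts of Theorem 1.1 follow. ∎

## 7. Extracting sums of Bernoulli polynomials from simplices

Fix $d\ge k\ge2$. In this section, implied constants are computable functions of $d$ and $k$. Let $\overline B_k(z)=B_k(\{z\})$, a continuous periodic function, and let
$$\phi(z)=\overline B_k(z)-\overline B_k\bigl(z+\tfrac12\bigr).$$

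**(7.1) Proposition.** *Let $n_1,\dots,n_{k-1}$ be positive integers coprime to $k$, with product $P$. Let $M\ge3$ be odd, let $g_i$ be residues with $g_i^{n_i}\equiv1\pmod M$, and let $x\in M^{-1}\mathbb Z\cap(-1,1)$. Then*
$$\Sigma(x)=\sum_{0\le j_i<n_i}\phi\bigl(g_1^{j_1}\cdots g_{k-1}^{j_{k-1}}x\bigr)$$
*can be found within error $(2M)^{-k}$ from the values $e_{d-k}(\Delta;1)$ of $O(1)$ simplices $\Delta\subset\mathbb R^d$ with*
$$b=O\bigl(\max_in_i\cdot\log(MP)\bigr).$$
*The additional time is $b^{1+o(1)}$.*

The proof takes the rest of the section.

### (7.2) A ring with explicit units

Let $A$ be a large constant multiple of $PM(2M)^k$. Choose odd integers $a_0,\dots,a_{k-1}$ with $iA\le a_i<iA+2M$ and
$$a_ig_i\equiv1\quad(i\ge1),\qquad a_0a_1\cdots a_{k-1}\equiv(-1)^{k+1}\pmod M.$$
Let
$$f(X)=\prod_{i=0}^{k-1}(X+a_i)+(-1)^k,\qquad R=\mathbb Z[X]/(f)=\mathbb Z[\theta],\qquad u_i=\theta+a_i.$$

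The polynomial $f$ changes sign on each interval $(-a_i-1,-a_i+1)$, so it has one root in each. It is irreducible. Indeed, a proper monic factor of positive degree misses the root near some $-a_i$. Its value at $-a_i$ then exceeds $1$ in absolute value, and yet divides $f(-a_i)=\pm1$.

We regard $R$ as a lattice in $R\otimes\mathbb R$, with basis $1,\theta,\dots,\theta^{k-1}$, and write $\operatorname{lc}$ for the last coordinate. Multiplication by $u_i$ has determinant $(-1)^kf(-a_i)=1$, so $u_i$ is a unit. For $j\in U=\mathbb Z^{k-1}$, let
$$w_j=u_1^{j_1}\cdots u_{k-1}^{j_{k-1}},\qquad g^j=g_1^{j_1}\cdots g_{k-1}^{j_{k-1}},\qquad |j|=j_1+\dots+j_{k-1}.$$

Let $y$ be $x$ times the value of the polynomial $(f(X)-f(0))/X$ at $\theta$. Then $\operatorname{lc}y=x$. Since $M$ divides $f(0)$, we have $\theta y\in R$, so $u_iy\equiv a_iy\pmod R$. Consequently
$$w_j^{-1}y\equiv g^jy\pmod R.\tag{7.2.1}$$
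Modulo $2$, all $u_i$ equal $u=\theta+1$, and $u^k=1$. Hence $w_j\equiv u^{|j|}\pmod{2R}$, and
$$\operatorname{lc}(w_j^{-1})\text{ is odd}\iff|j|\equiv1\pmod k.\tag{7.2.2}$$
Let $U'=\prod_ikn_i\mathbb Z\subset U$. For $j\in U'$ we have $w_j\equiv1\pmod{2R}$, and $w_j$ fixes both $y$ and $y+\frac12$ modulo $R$.

Let $\theta_*$ be the root of $f$ near $-a_0$, and let the linear form $\xi$ be evaluation at $\theta_*$. Then $\xi$ is multiplicative, does not vanish on $R\setminus\{0\}$, and
$$\xi(u_i)=iA+O(M)>0\qquad(i\ge1).$$
Let $\omega$ be the value of $f(X)/(X-\theta_*)$ at $\theta$. It is an eigenvector: $w_j\omega=\xi(w_j)\omega$. Since $f$ is irreducible, $\omega$ lies in no proper rational subspace. So Section 2.2 applies to the vectors $w_j$, with $\ell=\xi$.

### (7.3) A cocycle

For a rational point $y'$ and a tuple $\sigma=(j^1,\dots,j^k)\in U^k$, let $w=(w_{j^1},\dots,w_{j^k})$ and
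$$\Psi_{y'}(\sigma)=\operatorname{sgn}\det(w)\;F_0\bigl(y',C(w);\xi\bigr),$$
with $\Psi_{y'}(\sigma)=0$ if $w$ is dependent. By Lemma 2.3, $\Psi_{y'}$ vanishes on boundaries.

Multiplication by $w_j$ preserves $R$, the orientation and the ray of $\omega$, and it multiplies $\xi$ by a scalar. Since $F_0$ is homogeneous of degree $0$ in $\xi$,
$$\Psi_{y'}(j+\sigma)=\Psi_{w_j^{-1}y'}(\sigma).$$
In particular, $\Psi_{y'}$ is $U'$-invariant for $y'=y$ and for $y'=y+\frac12$.

Let $\mathbf e_i$ be the standard basis of $U$. For a permutation $\pi$ of $1,\dots,k-1$, let
$$\sigma_\pi=(0,\ \mathbf e_{\pi(1)},\ \mathbf e_{\pi(1)}+\mathbf e_{\pi(2)},\ \dots,\ \mathbf e_1+\dots+\mathbf e_{k-1}).$$
Let $\widehat\sigma_\pi$ be the same tuple with $kn_i\mathbf e_i$ in place of $\mathbf e_i$. We claim that for these two points $y'$,
$$Z(y'):=\sum_\pi\operatorname{sgn}\pi\ \Psi_{y'}(\widehat\sigma_\pi)=\sum_{j\in U/U'}\sum_\pi\operatorname{sgn}\pi\ \Psi_{w_j^{-1}y'}(\sigma_\pi).\tag{7.3.1}$$

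Indeed, the chain complex of tuples from $U$ and the singular complex of $\mathbb R^{k-1}$ are both free resolutions of $\mathbb Z$ over $U'$. Sending a tuple to its affine simplex therefore identifies the homology of the first complex modulo $U'$ with the homology of the torus $\mathbb R^{k-1}/U'$. The chains $\sum_\pi\operatorname{sgn}\pi\,\widehat\sigma_\pi$ and $\sum_j\sum_\pi\operatorname{sgn}\pi\,(j+\sigma_\pi)$ are oriented triangulations of the same fundamental box. They are cycles modulo $U'$, and both represent the fundamental class. Hence $\Psi_{y'}$ takes the same value on them.

### (7.4) The small cones

The generators corresponding to $\sigma_\pi$ are $v_i=u_{\pi(1)}\cdots u_{\pi(i)}$ for $i=0,\dots,k-1$. They are monic polynomials in $\theta$ of degrees $0,\dots,k-1$, so they form a basis of $R$ with determinant $1$. For any rational apex $y''$, the sum (2.1.2) has a single vector $\eta$, and $\eta_{k-1}\equiv-\operatorname{lc}y''\pmod1$.

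Since $z_i=\xi(v_i)\asymp A^i$, the term with $m=(0,\dots,0,k)$ dominates, and all other terms are $O(A^{\binom k2-1})$. The dominant term is
$$\frac{(-1)^kB_k(\eta_{k-1})}{k!}\cdot\frac{z_{k-1}^{k-1}}{z_0\cdots z_{k-2}}=\frac{\overline B_k(\operatorname{lc}y'')}{k!}\prod_{i=1}^{k-1}\xi(u_{\pi(i)})^i.$$
Summing over $\pi$ gives a Vandermonde determinant:
$$\sum_\pi\operatorname{sgn}\pi\ \Psi_{y''}(\sigma_\pi)=\kappa A^{\binom k2}\bigl(\overline B_k(\operatorname{lc}y'')+O(M/A)\bigr),\qquad\kappa=\frac{\det(p^i)_{p,i=1}^{k-1}}{k!}\ne0.$$

We insert this in (7.3.1) for $y'=y$ and $y'=y+\frac12$, and subtract. By (7.2.1) and (7.2.2), the difference of the Bernoulli terms at $j$ is $\phi(g^jx)$ if $|j|\equiv1\pmod k$, and is $0$ otherwise. Since $k$ is coprime to $n_i$, the residues of $j_i$ modulo $k$ and modulo $n_i$ are independent. Thus
$$Z(y)-Z\bigl(y+\tfrac12\bigr)=\kappa\,k^{k-2}A^{\binom k2}\bigl(\Sigma(x)+O(PM/A)\bigr).\tag{7.4.1}$$
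By the choice of $A$, the term $O(PM/A)$ is less than $(2M)^{-k}$ in absolute value.

### (7.5) The large cones

It remains to compute the left side of (7.4.1). Let $C$ be the cone of a tuple $\widehat\sigma_\pi$ with independent generators, which we now call $v_1,\dots,v_k$, and let $D$ be its index. The generators are congruent to $1$ modulo $2R$. They have $O(b)$ bits, with $b$ as in the proposition, and are found by repeated squaring.

To decide which facets belong to $C$, we need the signs of the coordinates of $\omega$ in the basis $v_i$. After multiplication by $D$, these are non-zero elements of $\mathbb Z[\theta_*]$ with $O(b)$-bit coefficients. Their norms are non-zero integers, so their absolute values are at least $2^{-O(b)}$. Newton's iteration for $\theta_*$ gives the signs in quasi-linear time.

For odd $n$, let $\Pi_n$ be the set of points $y+\frac12\sum s_iv_i$ with $s_i\in[0,n)$ or $s_i\in(0,n]$, in accordance with $C$. With $v_I=\sum_{i\in I}v_i$, we have
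$$[\Pi_n]=\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}\bigl[y+\tfrac n2v_I+C\bigr],\qquad\tfrac n2v_I\equiv\tfrac{|I|}2\pmod R.$$
Therefore $|\Pi_n\cap R|$ is the constant term in $\tau$ of
$$\sum_I(-1)^{|I|}e^{\tau n\xi(v_I)/2}\,F\bigl(y+\tfrac{|I|}2,C;\tau\xi\bigr).$$
This constant term is a polynomial $p(n)$, and
$$p(0)=2^{k-1}\Bigl(F_0(y,C;\xi)-F_0\bigl(y+\tfrac12,C;\xi\bigr)\Bigr).\tag{7.5.1}$$

Now we add $d-k$ ordinary coordinates $s_{k+1},\dots,s_d$ and identify $R\oplus\mathbb Z^{d-k}$ with $\mathbb Z^d$. All coordinates $s_i$ of lattice points lie in $(DM)^{-1}\mathbb Z$. Let
$$\delta_i=\pm\frac i{(2d+1)DM},$$
with the plus sign exactly when $i\le k$ and $s_i=0$ is excluded from $\Pi_n$. The closed box $Q_n=\{\delta_i\le s_i\le n+\delta_i\}$ contains $p(n)n^{d-k}$ lattice points. The hyperplanes $s_i-\delta_i=s_{i'}-\delta_{i'}$ contain no lattice points, and they cut $Q_1$ into $d!$ rational simplices $\Delta$ with $O(b)$-bit data.

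Let $t$ be an even common denominator of their vertices, and let $n\equiv1\pmod t$. Then $nQ_1$ is a lattice translate of $Q_n$, and the same translation takes the cutting hyperplanes to their dilates. Hence
$$\sum_\Delta|n\Delta\cap\mathbb Z^d|=p(n)\,n^{d-k},\qquad\text{so}\qquad\sum_\Delta e_{d-k}(\Delta;1)=p(0).$$
Together with (7.5.1) and (7.4.1), this proves Proposition 7.1. ∎

*Remark.* The values $e_{d-k}(\Delta;1)$ can be interpolated from the numbers $|n\Delta\cap\mathbb Z^d|$ for $n=1,1+t,\dots,1+dt$. So counting integer points in simplices with $O(b)$-bit data suffices as well.

## 8. Proof of Theorem 1.4

**(8.1) Lemma.** *In the setting of Section 7, let $n_1,\dots,n_{k-1}$ be pairwise coprime and coprime to $k$, with product $P$. Let $\nu_1,\dots,\nu_m:\mathbb Z\to\{0,1\}$ be functions given by tables, with periods $\ell_1,\dots,\ell_m$ dividing $P$, and let $\ell=\sum\ell_i$. Whether they have a common zero can be decided from $O(1)$ values $e_{d-k}(\Delta;1)$ with*
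$$b=O\bigl(\max_in_i\cdot(\log P+\ell\log2m)\bigr).$$
*The additional time is $b^{1+o(1)}+(\ell+\log P)^{O(1)}$.*

*Proof.* We may assume that $\nu=\sum\nu_i$ is not identically zero. Let
$$B=4(k+1)m,\qquad M=\operatorname{lcm}_i(B^{\ell_i}-1),\qquad\beta=\frac1{B-1},\qquad x=(k+1)\sum_{J\ge0}\nu(J)B^{-J-1}.$$
Then $M$ is odd, $B^P\equiv1\pmod M$, and $x,\beta\in M^{-1}\mathbb Z$. Let $g_i=B^{P/n_i}\bmod M$. As $j$ varies, the exponent $J=\sum j_iP/n_i$ runs once through the residues modulo $P$. Since $B\beta\equiv\beta\pmod1$, we get
$$\Sigma(x-t\beta)=\sum_{J=0}^{P-1}\phi(z_J-t\beta),\qquad z_J=\{B^Jx\}=(k+1)\sum_{i\ge0}\nu(J+i)B^{-i-1},$$
for $t=0,\dots,k$.

We have $1/M\le z_J<\frac12$ and $k\beta<\frac12$. If $\nu(J)=0$, then $z_J\le(k+1)m\beta/B<\beta$. If $\nu(J)\ge1$, then $z_J\ge(k+1)/B\ge k\beta$.

Since $B_k(z+1)-B_k(z)=kz^{k-1}$, on the interval $(-\frac12,\frac12)$ we have
$$\phi(z)=B_k(z)-B_k\bigl(z+\tfrac12\bigr)+\begin{cases}kz^{k-1}&\text{if }z<0,\\0&\text{if }z\ge0.\end{cases}$$
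The $k$-th difference annihilates polynomials of degree less than $k$. So $\sum_t(-1)^t\binom kt\phi(z-t\beta)$ equals $0$ for $k\beta\le z<\frac12$, and equals $-kz^{k-1}$ for $0<z<\beta$. Therefore
$$\sum_{t=0}^k(-1)^t\binom kt\Sigma(x-t\beta)=-k\sum_{\substack{0\le J<P\\ \nu(J)=0}}z_J^{k-1}.$$
The right side is $0$ if there is no common zero, and is at most $-kM^{1-k}$ otherwise. Proposition 7.1 gives the left side within $M^{-k}$, which distinguishes the two cases. ∎

### (8.2) Proof of Part 1

We may assume $k\ge3$ and $N>k$. By Bertrand's postulate, there are distinct primes $n_1,\dots,n_{k-1}$ between $N$ and $2^kN$. An integer $J$ encodes the $k-1$ vertices $(J\bmod n_i)\bmod N$, and every tuple of vertices arises.

For $i<i'$, let $\nu_{ii'}(J)=0$ if the two corresponding vertices are distinct and adjacent, and $\nu_{ii'}(J)=1$ otherwise. This function has period $n_in_{i'}$, and the common zeros encode the cliques. Lemma 8.1 with $d=k$ gives $b\le f(k)N^3$. ∎

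### (8.3) Proof of Part 2

First we reduce the width to $w=\lceil\sqrt N\rceil$, following Schuler [Sc05]. While some clause has more than $w$ literals, we branch: either we keep only its first $w$ literals, or we set these $w$ literals to false and simplify. Along a branch, the first choice occurs at most $N^{O(1)}$ times and the second at most $\sqrt N$ times. We obtain $2^{o(N)}$ formulas of width at most $w$, and the original formula is satisfiable exactly when one of them is.

Split the variables into $\lceil N/\lambda\rceil$ blocks of size at most $\lambda=\lceil N^{1/4}\rceil$. For large $N$ we can assign to the blocks distinct primes $p>k$ between $2^\lambda$ and $2^{\lambda+1}$. An integer $J$ assigns to a block the last binary digits of $J\bmod p$, and every assignment arises. We distribute the primes evenly among $k-1$ products $n_i$, so that $n_i\le2^{N/(k-1)+o(N)}$.

The indicator that a given clause is violated has a period dividing $P$ and at most $2^{(\lambda+1)w}=2^{o(N)}$. Lemma 8.1 gives $b\le2^{N/(k-1)+o(N)}$, and the claim follows. ∎

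### (8.4) Proof of Part 3

Split the variables into $k$ nearly equal groups. Let $V_p$ be the set of assignments to the $p$-th group, and let $V$ be the disjoint union of the $V_p$. A full assignment is a *transversal* $I\subset V$, with one element in each $V_p$.

For each clause and each $p$, form the subset of $V$ that consists of

- the elements of $V_1,\dots,V_{p-1}$ that do not satisfy the clause,
- the elements of $V_p$ that satisfy it, and
- all elements of $V_{p+1},\dots,V_k$.

Call these subsets $A_1,\dots,A_{km}$. The number of clauses satisfied by $I$ is $h(I)=|\{r:I\subset A_r\}|$. We compute $h^*=\max_Ih(I)$.

Let $Y$ be a large multiple of $(km)!$. The numbers $X_r=1+rY$ are pairwise coprime. Let $d=|V|+k$, with coordinates indexed by $V$ and by $k$ additional symbols. Let $G_r$ be the group of vectors $\psi$ of $X_r$-th roots of unity such that $\psi_i=1$ for $i\notin A_r$ and $\prod_{i\in V_p}\psi_i$ does not depend on $p$. Let $G=\prod_rG_r$.

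For $S\subset\{1,\dots,k\}$, let $G^S$ consist of the $\psi\in G$ supported in $\bigcup_{p\in S}V_p$. Let $\Lambda^S\subset\mathbb Z^d$ be the common kernel of these characters. It has index $|G^S|$ and contains $(\prod X_r)\mathbb Z^d$, and its Hermite basis can be computed in polynomial time. In this basis, $\{z\ge0,\ \sum z_i\le1\}$ becomes a rational simplex $\Delta^S$ with $b=O(\log d+\sum\log X_r)$. Its Ehrhart series is
$$\sum_{n\ge0}|n\Delta^S\cap\mathbb Z^d|\,s^n=\frac1{|G^S|}\sum_{\psi\in G^S}\frac1{(1-s)\prod_i(1-\psi_is)}.$$

Poles at $s\ne1$ have order at most $|V|=d-k$ and do not affect $e_{d-k}$. The term of $\psi$ contributes $0$ to $|G^S|e_{d-k}$ if $|\operatorname{supp}\psi|>k$. If $|\operatorname{supp}\psi|=k$, it contributes $\frac1{(d-k)!}\prod_{\psi_i\ne1}(1-\psi_i)^{-1}$.

Inclusion-exclusion over $S$ retains only those $\psi$ whose support meets every $V_p$. Such a $\psi$ contributes only if its support is a transversal $I$. In that case it is constant on $I$, and its value is an arbitrary root of unity $\zeta\ne1$ of order dividing $X_I=\prod_{r:I\subset A_r}X_r$. Thus
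$$(d-k)!\sum_S(-1)^{k-|S|}|G^S|\,e_{d-k}(\Delta^S;1)=\sum_I\vartheta(X_I),\qquad\vartheta(X)=\sum_{\zeta^X=1,\ \zeta\ne1}\frac1{(1-\zeta)^k}.\tag{8.4.1}$$

The residue theorem for $X/\bigl(s(s^X-1)(1-s)^k\bigr)$ shows that $\vartheta$ is a polynomial in $X$ of some degree $a\le k$. Since $\vartheta(1)=0\ne\vartheta(2)$, we have $a\ge1$. For large $Y$, all non-zero terms $\vartheta(X_I)$ have the same sign.

So (8.4.1) vanishes if $h^*=0$. Otherwise its absolute value lies between constant multiples of $Y^{ah^*}$ and of $|V|^k(2kmY)^{ah^*}$. For a suitable $Y$ with $(Nm)^{O(1)}$ bits, these ranges are disjoint for different $h^*$. Hence $2^k$ values of $e_{d-k}$, with $d=O(2^{N/k})$ and $b=(Nm)^{O(1)}$, determine $h^*$. The reduction itself takes time $d^c(Nm)^{O(1)}$. ∎

## 9. Extensions and further questions

### (9.1) Arbitrary polytopes

Let a polytope in $\mathbb R^d$ be given by $m$ integer inequalities of total size $L$. Relaxing the $i$-th inequality by $\delta^i$, for a small $\delta>0$ of polynomial bit size, preserves the integer points and makes the polytope simple or empty. It has at most $\binom md$ vertices. Brion's theorem and Part 2 of Proposition 5.1 then count the integer points in time $L^{O(d)}$, in place of $L^{O(d\log d)}$. By Theorem 1.4, time $f(d)L^{o(d)}$ is impossible unless $k$-cliques can be found in time $f(k)N^{o(k)}$.

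### (9.2) Closed formulas

The decomposition of Proposition 3.1 does not depend on the apex. For the apex $n\beta_I$, each $\eta_i$ in (2.1.2) is the fractional part of an affine function of $n$, or $1$ minus such a fractional part. So (6.1) and (6.3) express $e_{d-k}(\Delta;n)$ as a step polynomial in $n$, as in [B+12], now of size $k^{O(k)}(db)^{k+O(1)}$.

### (9.3) What remains open

For arbitrary algorithms our lower bounds are conditional, and they treat $d$ and $b$ separately. We do not know whether the product $d^kb^{k-1}$ is necessary when both parameters grow. We also do not know whether Part 2 of Theorem 1.4 extends to formulas with exponentially many clauses, or whether the lower bound of Theorem 1.3 survives if the signs in (1.2.1) are replaced by arbitrary rational coefficients.
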